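\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}

\title{New Upper Bounds for Trace Reconstruction of Compressible Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any $n$-bit string of substring complexity $\delta$ can be reconstructed from $\exp\big((\log n)^{\gamma+o(1)}(\log 2\delta)^{2-\gamma}\big)$ traces, where $\gamma=\log_4(14/3)<1.112$. This lowers the bound $\exp((\log n)^{3+o(1)})$ to $\exp((\log n)^{1.112})$ for highly compressible strings, for which no exponent below $1$ is possible.
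\end{abstract}

\maketitle

\section{Introduction}

A \textit{trace} of $x\in\{0,1\}^n$ is the subsequence left when every bit of $x$ is deleted independently with probability $q$. Trace reconstruction asks how many independent traces determine $x$. Throughout, $q\in(0,1)$ is fixed, $p=1-q$, and $\mu_x$ is the law of one trace. Given $n$ and traces $w^1,\dots,w^T$, the \textit{maximum likelihood estimator} returns a string $y\in\{0,1\}^n$ maximizing $\prod_j\mu_y(w^j)$.

The question goes back to Batu, Kannan, Khanna, and McGregor [1]. Their linear lower bound was raised to $\widetilde\Omega(n^{5/4})$ by Holden and Lyons [2], to $\widetilde\Omega(n^{3/2})$ by Chase [3], and recently to $n^{\Omega(\log\log n)}$ by OpenAI [10]. Upper bounds of the form $\exp(n^c)$ were proved in [4]--[7]. Burudgunte, Valiant, and Wang [8] then found a quasipolynomial bound, which OpenAI [9] sharpened to $\exp(O((\log n)^3(\log\log n)^6))$. What remains to be found is the power of $\log n$ in the exponent, which these results place between $1$ and $3$.

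The hard strings of [1]--[3] are periodic apart from one defect, and those of [10] are built from powers and Prouhet--Thue--Morse patterns. It is therefore natural to ask how hard a compressible string can be. The \textit{substring complexity} $\delta(x)$ is the least $\delta$ such that $x$ has at most $\delta\ell$ distinct contiguous substrings of each length $\ell$. It is at most the number of phrases in the Lempel--Ziv parse of $x$, and at most the size of any grammar generating $x$ (see [11]).

\begin{theorem}
Let $\gamma=\log_4(14/3)=1.111\ldots$, and fix $q\in(0,1)$ and $\ep>0$. For all large $n$ and every $x\in\{0,1\}^n$, the maximum likelihood estimator recovers $x$ with probability at least $1-2^{-n}$ from
$$\exp\Big((\log n)^{\gamma+\ep}\,(\log 2\delta(x))^{2-\gamma}\Big)$$
traces.
\end{theorem}

The estimator is not told $\delta(x)$, and the competing strings $y$ are arbitrary. The two extreme cases are as follows.

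\begin{theorem}
A string whose Lempel--Ziv parse has $\exp((\log n)^{o(1)})$ phrases can be reconstructed from $\exp((\log n)^{1.112})$ traces. An arbitrary string can be reconstructed from $\exp((\log n)^{2+o(1)})$ traces.
\end{theorem}

The strings of [3] have parses of bounded size, so for compressible strings the right power of $\log n$ lies between $1$ and $1.112$. We do not determine it, nor do we determine the worst case power.

As in [8] and [9], we pass repeatedly from a scale $R$ to the scale $R^2$ by multiplying Fourier coefficients. The four-factor phase argument and the Gaussian unfolding in Section 3.2 are adapted from [9]; by averaging over several bandwidths we make a step multiply the logarithm of the sample size by $4$ rather than $8$. Lemma 1 rests on the generating function identity of [5]--[7].

The main new idea is to separate several strings at once. A compressible string contains a long repeat, and continuing the repeat yields an auxiliary string $U$. Products of only two Fourier coefficients then separate $x$ from $y$, provided the statistics of $U,x,y$ at the previous scale are far from collinear. Areas are in turn controlled by volumes of four strings, and so on. The resulting recursion grows by $\sqrt{14/3}$ per step.

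In Section 2 we reduce Theorem 1 to a total variation estimate and introduce the statistics we use. We prove the estimate in Section 3, postponing four analytic lemmas to Section 4.

\section{A Warmup to the Proof of Theorem 1}

Assume $\ep<1/100$, and take $\eta>0$ sufficiently small in terms of $\ep$. The letter $C$ denotes absolute constants, while $C_\eta$ may depend on $\eta,\ep,q$. Both may change from line to line. Take $n$ large and put
$$L=\log n,\qquad K=L^\ep,\qquad M=L^{A_0},\qquad \lambda=\sqrt{14/3}=2^\gamma,$$
where $A_0$ is a large absolute constant. We will show that, for all $y\ne x$ in $\{0,1\}^n$,
\begin{equation}\label{main}
\TV(\mu_x,\mu_y)\ge\exp\big(-L^{\gamma+4\ep}(\log2\delta(x))^{2-\gamma}\big).
\end{equation}
Given $T$ traces of $x$, the chance that $y$ is at least as likely as $x$ is at most
$$\Big(\sum_w\sqrt{\mu_x(w)\mu_y(w)}\Big)^T\le e^{-T\cdot\TV(\mu_x,\mu_y)^2/2}.$$
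So Theorem 1 follows from \eqref{main} by a union bound, after renaming $\ep$.

From now on a \textit{string} is a finitely supported map $\Z\to\{0,1\}$; we pad elements of $\{0,1\}^n$ with zeros. Call $z=e^{-s+i\theta}$ \textit{admissible} if $s>0$ and $|\theta|\le Ks+\sqrt{s/M}$. A \textit{monomial} is a function $f_x(t)$ obtained from the function $x_t$ by pointwise products and by the operations
$$(R_zf)_x(t)=\frac{1-|z|}{M}\sum_{a\ge0}z^af_x(t-a),\qquad z\text{ admissible}.$$
Its \textit{degree} is the number of operations $R_z$ in its expression. A \textit{signal} is an integral of monomials against a complex measure of mass at most $1$. Its degree is the largest degree of these monomials, and it has \textit{memory} $H$ if every $z$ involved has $s\ge1/H$.

Signals are bounded by $1$, commute with shifts, and are closed under products and conjugation. The value $f_x(t)$ depends only on the bits at times at most $t$. Each of our signals is built in at most $C\log L+C_\eta$ rounds, and a round takes degree $m$ to degree at most $C(m+1)$. We can thus choose $A_0$ so that \textit{all degrees below are less than $\sqrt M$}. By a union bound over the geometric delays $a$, a signal of memory $H$ then satisfies
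\begin{equation}\label{local}
|f_x(t)-f_y(t)|\le2Me^{-d/(MH)}\quad\text{if $x$ and $y$ agree on }[t-d,t].
\end{equation}
For $\Re\zeta>0$ write $\wh f_x(\zeta)=\sum_tf_x(t)e^{-\zeta t}$. The first lemma says that traces detect these transforms.

\begin{lemma}
There is $c=c(q)>0$ such that, if $x,y\in\{0,1\}^n$, $f$ is a signal, $e^{-\zeta}$ is admissible, and $\Re\zeta\le1$, then
$$|\wh f_x(\zeta)-\wh f_y(\zeta)|\le\frac M{\Re\zeta}\,\TV(\mu_x,\mu_y)^{c/K^2}.$$
\end{lemma}

The second lets us form new signals. Let $\beta=\beta_{N,\rho}$ be the law of a sum of $N$ independent uniform elements of $\{0,\dots,\rho-1\}$. Note that $|\wh\beta(\zeta)|\ge1/2$ if $\Re\zeta\ge0$ and $N(\rho-1)|\zeta|\le1/2$.

\begin{lemma}
Suppose $N\rho\le H\le e^N/6$ and $16/\rho\le K/H+1/\sqrt{MH}$. Consider a polynomial in quantities $(\beta*f)_x(t-d)$, where each $f$ is a signal of memory $H$ and $0\le d\le H$. Suppose it has degree at most $20$, no constant term, and coefficients of total modulus at most $B$. Then, up to a uniform error $CBHe^{-N}$, it equals $B(15MH)^{20}$ times a signal of memory $H$.
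\end{lemma}

\section{Proving Inequality \eqref{main}}

\subsection{Two Facts from Complex Analysis}

For $\zeta_0=s_0+i\omega_0$ with $s_0>0$, let $\pi_{\zeta_0}$ be the Cauchy law with center $\omega_0$ and width $s_0$. Let $\nu_{\zeta_0}$ be this law conditioned on $|\omega-\omega_0|\le s_0/\eta$. Suppose $0\le s\le\eta s_0$, $|\zeta_1-\zeta_0|\le\eta s_0$, and $\Psi$ is holomorphic and bounded by $1$ on $\Re\zeta\ge s$. Then
\begin{equation}\label{poisson}
\int\log|\Psi(s+i\omega)|\,d\nu_{\zeta_0}(\omega)\ge(1+C\eta)\log|\Psi(\zeta_1)|.
\end{equation}
Indeed, $\log|\Psi|$ is subharmonic and nonpositive, and the density of $\nu_{\zeta_0}$ is at most $1+C\eta$ times the Poisson kernel at $\zeta_1$.

The next lemma replaces a determinant of values at nearby points by a determinant of derivatives at one point. Let $e_1,\dots,e_k$ be holomorphic maps from the unit disc to $\mathbb C^d$. A \textit{row of order $a$ at $z$} is a vector $(e^{(a)}_{1,\alpha}(z),\dots,e^{(a)}_{k,\alpha}(z))$ with $\alpha\le d$. For a disc $D$, let $\Vol(D)$ be the supremum of the modulus of the determinant of $k$ rows of order $0$ at points of $D$.

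\begin{lemma}
There is $r=r(\eta)\in(0,\eta)$ with the following property. Suppose $k\le10$, $V\ge2$, $\Vol(|z|<1)\le1$, and $\Vol(|z|\le r)\ge e^{-V}$. Then at some point $z$ with $|z|\le\eta$ there are $k$ rows, of orders less than $k$, whose determinant has modulus at least $V^{-C_\eta}e^{-(1+\eta)V}$. Moreover, every row at $z$ of order at most $k^2$ is a combination of these rows with coefficients of modulus at most $V^{C_\eta}$.
\end{lemma}

\subsection{Separating Two Arbitrary Strings}

This subsection makes no use of compressibility. It supplies the start of the main induction.

\begin{proposition}
Let $x,y$ be strings that first differ at $0$, and let $\exp(-L^{1.1})\le s\le1$. There are a signal $f$ of memory $L^3/s$ and a frequency $|\omega|\le2s/\eta$ with
$$|(\wh f_x-\wh f_y)(s+i\omega)|\ge\exp\big(-C_\eta(\log(L/s))^{2+\ep}\big).$$
\end{proposition}

We first set up one step of the proof. Let $J_0=\lceil1/\eta\rceil+2$. Suppose $s\le\eta^{4J_0}$, $s'\le\eta s$, $\eta^{-1}\log(M/s')\le F\le L^3$, and, for a large $C_\eta$,
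\begin{equation}\label{adm}
C_\eta F^2s\le Ks'\qquad\text{or}\qquad C_\eta MF^3s^2\le s'.
\end{equation}
Put $S=3s\eta^{-4J_0-1}$, $N=\lceil F/\eta\rceil$, $\rho=\max(1,\lfloor1/(2NS)\rfloor)$, and $H=F/s'$. Then Lemma 2 applies, and $|\wh\beta(\zeta)|\ge1/2$ when $\Re\zeta\ge0$ and $|\zeta|\le S$. With $w=\sqrt{\eta F}/s'$, define the \textit{mode} of frequency $\omega$ of a signal $f$ by
$$A_x(f,\omega)=\frac1{3w}\sum_t(\beta*f)_x(t)\,e^{-t^2/w^2-i\omega t}.$$
Modes are bounded by $1$, and the conjugate of a mode is a mode of the opposite frequency.

\begin{lemma}
Let $x,y$ be strings that agree at all negative times.

\textup{(a)} If $\Re\zeta\ge s$, $|\zeta|\le S$, and $|(\wh f_x-\wh f_y)(\zeta)|\ge e^{-V}$ with $V\le2F$, then for some real $\xi$ with $|\xi|\le\Re\zeta/2$,
$$\int\log\tfrac12|A_x(f,\omega)-A_y(f,\omega)|\,d\pi_{\zeta+\xi}(\omega)\ge-V-C\eta F.$$

\textup{(b)} Let $\Pi$ be a product of at most $10$ modes of signals of memory $L^3/s'$, with total frequency $h$. There are signals $g^\xi$ of memory $L^3/s'$ and a measure $\mu$ on $|\xi|\le s'/\eta$ of mass at most $e^{C\eta F}$, all independent of $x$ and $y$, such that
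$$\Big|\Pi_x-\Pi_y-\int(\wh g^{\,\xi}_x-\wh g^{\,\xi}_y)(s'+ih+i\xi)\,d\mu(\xi)\Big|\le e^{-200F}.$$
\end{lemma}

\begin{proof}[Proof of Proposition 4]
Let $s_j=s\eta^{-4j}$ for $1\le j\le J_0$. We claim that if the conclusion holds at every $s_j$ with lower bound $e^{-F}$, then it holds at $s'$ with lower bound $e^{-(4+C\eta)F}$.

Let $f_j$ be the signal for $s_j$. With the modes evaluated at $(f_j,\omega)$, put
$$\varphi_j(\omega)=-\log\tfrac12|A_x-A_y|,\qquad\psi_j(\omega)=-\log\max(|A_x|,|A_y|).$$
Then $0\le\psi_j\le\varphi_j$, and Lemma 5(a) gives a Cauchy law $\pi_j$ with $\int\varphi_j\,d\pi_j\le(1+C\eta)F$. The interval $I_j=[-s_j/\eta^2,s_j/\eta^2]$ has $\pi_j$-measure at least $1-C\eta$. Translation by $u\in I_{j-1}$ changes the density of $\pi_j$ by a factor at most $1+C\eta$. Define
$$m(u)=\inf_{j,\omega}\big(\psi_j(\omega)+\psi_j(\omega+u)\big),\qquad m_j=\sup_{u\in I_j}m(u).$$
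Averaging over $\pi_{J_0}$ gives $m_1\le\dots\le m_{J_0-1}\le(2+C\eta)F$. So we may fix $2\le j<J_0$ with $m:=m_j\le m_{j-1}+C\eta F$. For $u\in I_{j-1}$ and all $\omega$,
$$\min(m,\psi_j(\omega))+\min(m,\psi_j(\omega+u))\ge m(u).$$
Integrating gives $\int\min(m,\psi_j)\,d\pi_j\ge m/2-C\eta F$. Hence some $u\in I_j$ satisfies
\begin{equation}\label{goodu}
\varphi_j(u)-\min(m,\psi_j(u))\le F-m/2+C\eta F.
\end{equation}

Let $\Delta$ be the supremum of $|\Pi_x-\Pi_y|$ over products of at most four modes of $f_1,\dots,f_{J_0}$ or their conjugates, with total frequency in $[-s',s']$. By Lemma 5(b), the claim will follow from $\Delta\ge e^{-(4+C\eta)F}$. We may therefore assume $\Delta\le e^{-2m-10}$.

Take points $0=u_0,u_1,\dots,u_l=u$ with steps at most $s'$ and $l\le C_\eta/s'$. For each $a\le l$, choose $j'$ and $\omega$ with $\psi_{j'}(\omega)+\psi_{j'}(\omega+u_a)\le m+1$, and let $\Pi^a=A(f_{j'},\omega+u_a)\overline{A(f_{j'},\omega)}$. Each of these two modes has $\big||A_x|^2-|A_y|^2\big|\le\Delta$, so $|\Pi^a_x|\ge e^{-m-1}/4$.

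Put $\kappa_a=\Pi^a_y/\Pi^a_x$. Applying the definition of $\Delta$ to $\Pi^0$, $|\Pi^a|^2$, and $\Pi^{a+1}\overline{\Pi^a}$ shows that $\kappa_0$, $|\kappa_a|^2$, and $\kappa_{a+1}\overline{\kappa_a}$ are all within $16e^{2m+2}\Delta$ of $1$. Thus $|\kappa_l-1|\le C(l+1)e^{2m}\Delta$. Applying it to $\Pi^l\,\overline{A(f_j,u)}$ now gives
$$e^{-\varphi_j(u)}\le Ce^m\Delta+C(l+1)e^{2m-\psi_j(u)}\Delta.$$
By \eqref{goodu}, $\Delta\ge e^{-F-3m/2-C\eta F}\ge e^{-(4+C\eta)F}$, which proves the claim.

For $s'\in[\eta^{4J_0+1},1]$, the signal $x_t$ gives a lower bound $1/C_\eta$. This follows from compactness of the set of power series with coefficients in $\{0,\pm1\}$ and nonzero constant term. Let $A_1=A_1(\eta)$ be large. For smaller $s'\ge L^{-A_1}$, use the claim with $s=\min(s'L^{\ep/2},\eta^{4J_0})$ and the first option in \eqref{adm}. This takes at most $C_\eta$ steps, so $F\le C_\eta\log L$. For $s'<L^{-A_1}$, use $s=(s')^{1/2+\eta}$ and the second option. Each such step multiplies $\log(1/s)$ by at least $2-C\eta$ and $F$ by $4+C\eta$, which gives the stated bound.
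\end{proof}

\subsection{Volumes of Families}

Write $\delta=\delta(x)$. Fix $A=A(\eta)$ large, and from now on put
$$Q=\lceil\delta L^A\rceil,\qquad\sigma_j=Q^j,\qquad J=2^{15},\qquad N=\lceil L^5\rceil.$$
\textit{Block $i$} is the set of integers in $[iJ,(i+1)J)$. A quantity is \textit{negligible} if its modulus is at most $e^{-L^5/C}$.

A \textit{family of size $k$} is a set $X=\{x^0,\dots,x^k\}$ of $k+1$ distinct strings. Its \textit{branch times} are the times at which two members first differ, and its \textit{spread} is the diameter of the set of branch times. It is a \textit{$D$-family} if, for any two members, the left-infinite word preceding their first difference has at most $D\ell$ substrings of each length $\ell$.

The \textit{determinant on $X$} of functions $\phi_1,\dots,\phi_k$ of a string is $\det(\phi_a(x^b)-\phi_a(x^0))_{a,b=1}^k$. Given a set $\mathcal F$ of signals, put the time origin at the first branch time. Let $W_X(\zeta)$ be the largest modulus of the determinant on $X$ of $k$ functions $\partial^a\wh f(\zeta)$ with $f\in\mathcal F$ and $a<k^2$. Set
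$$(c_1,\dots,c_{10})=(1,\ \lambda,\ \tfrac{11}3,\ 5.9,\ 9.7,\ 16.9,\ 31,\ 60,\ 120,\ 250).$$

\medskip
\noindent\textbf{Hypothesis $\mathcal H(i,F,D)$.} \textit{For each $D$-family $X$ of size $k\le10$, the following holds for all but at most two $j$ in block $i$. If the spread of $X$ is at most $\sigma_j$, then for some set of at most $k$ signals of memory $\sigma_{(i+1)J+2}$,}
\begin{equation}\label{hyp}
\int\log\big(W_X(\sigma_{j+1}^{-1}+i\omega)+e^{-L^4}\big)\,d\nu_{1/\sigma_j}(\omega)\ge-c_kF.
\end{equation}

We always verify \eqref{hyp} by means of the next lemma.

\begin{lemma}
Let $X$ have size $k\le10$ and first branch time $0$. Let $\sigma=\sigma_j\in[Q,e^{CL^3}]$ and $0\le\tau\le Q\sigma$. Let $g^1,\dots,g^k$ be signals whose values at each time $t<\tau$ differ negligibly across $X$. Suppose the functions $\sum_{t\ge\tau}g^a(t)e^{-\zeta_a(t-\tau)}$, where $|\sigma\zeta_a-1|\le r/2$, have determinant on $X$ of modulus at least $e^{-V}$, with $2\le V\le L^4$. Then the left side of \eqref{hyp} is at least $-(1+C\eta)V-C\log\sigma$.
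\end{lemma}

\begin{proof}
Divide the transforms by $\sigma^C$ and apply Lemma 3 on the disc $|\sigma\zeta-1|<1/2$. The resulting determinant of derivatives is holomorphic and bounded by $\sigma^C$ on $\Re\zeta\ge1/(Q\sigma)$, so \eqref{poisson} applies. On the line $\Re\zeta=1/(Q\sigma)$, moving the origin from $\tau$ to $0$ costs a factor $\sigma^C$, and the omitted terms are negligible.
\end{proof}

\begin{proposition}
$\mathcal H(4,F_0,D)$ holds for every $D$, with $F_0=C_\eta(\log Q)^{2+\ep}$.
\end{proposition}

\begin{proof}
Let $j$ be in block $4$, and let the branch times of $X$ lie in $[0,\sigma_j]$. Use the setting of Lemma 5 with $s'=1/\sigma_j$, $s=s'/\eta$, and $F=C_\eta(\log Q)^{2+\ep}$. For $a<b$, Proposition 4 and Lemma 5(a) give a mode $A^{ab}$, of frequency at most $C_\eta s'$ in modulus, whose values on $x^a$ and $x^b$ differ by at least $e^{-3F}$. The functions $\phi_b=\prod_{a<b}(A^{ab}-A^{ab}_{x^a})$ have a triangular matrix on $X$, with determinant at least $e^{-165F}$ in modulus.

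By Lemma 5(b) and multilinearity, some functions $\wh g^{\,a}(s'+i\omega_a)$ with $|\omega_a|\le C_\eta s'$ have determinant at least $e^{-167F}$ in modulus. Replace every $\omega_a$ by $z\omega_a$. The determinant becomes a holomorphic function of $z$, bounded by $\sigma_j^C$ on a strip $|\Im z|\le1/C_\eta$. By the two-constants theorem, its modulus is at least $e^{-C_\eta F}$ at some $z$ with all $|z\omega_a|\le rs'/2$. Apply Lemma 6 with $\tau=0$.
\end{proof}

The heart of the paper is the following step, which nearly squares the scale.

\begin{proposition}
Let $i\ge4$, let $D\le\delta+L$ be an integer, and let $\eta^{-1}\log\sigma_{iJ}\le F\le L^3$. Then $\mathcal H(i,F,D+2)$ implies $\mathcal H(2i-2,(\lambda+C\eta)F,D)$.
\end{proposition}

We prove it in the next two subsections, under its assumptions. Put
$$i'=2i-2,\qquad H_1=\sigma_{(i'+1)J},\qquad\rho=\sigma_{iJ-1},\qquad\beta=\beta_{N,\rho}.$$
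Lemma 2 applies with $H=H_1$ and with $H=Q^2H_1$, because $256MQ^2H_1\le\rho^2$. Call a quantity \textit{moderate} if its modulus is at most $\sigma_{iJ}^C$. Moderate factors are at most $e^{C\eta F}$.

\subsection{Families with Distant Branch Times}

Suppose the branch times of a family $Y$ are divided into consecutive groups, called \textit{clusters}. For a cluster $I$, sort the members of $Y$ into classes according to their bits before $I$. Each class splits into subclasses according to the bits through the end of $I$. If a class has at least two subclasses, choose one string from each, and call the resulting family a \textit{node} in $I$.

Working backwards from the last cluster, we see that stars drawn on the nodes form a spanning tree of $Y$. Thus the sizes $k_v$ of the nodes add up to the size of $Y$. Also, up to sign, determinants on $Y$ can be computed with the differences within nodes as columns. Define
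$$\cost(Y)=\sum_vc_{k_v}+\sum_{\{u,v\}}\min(k_u,k_v),$$
where the second sum is over pairs of distinct nodes in the same cluster.

\begin{lemma}
If $Y$ has size $k\le10$, then $\cost(Y)\le c_k$, with one exception. In the exception, $k=3$, $\cost(Y)=4$, and any three members of $Y$ form a family of cost $2$.
\end{lemma}

\begin{proof}
The sequence $0,c_1,\dots,c_{10}$ is convex, which settles the case where no two nodes share a cluster. Otherwise there are at least three nodes, so the first sum is at most $c_{k-2}+2$. Suppose cluster $I$ has $m_I$ nodes, of total size $k_I$. Then $m_I-1\le\sum_{I'<I}k_{I'}$, so the second sum is an integer not exceeding
$$\sum_I\frac{(m_I-1)k_I}2\le\frac{k^2-\sum_Ik_I^2}4\le\frac{k^2-k-2}4.$$
This suffices for $5\le k\le10$. For $k=4$ the second sum equals $1$, and $\lambda+3<c_4$. For $k=3$ there is one node in the first cluster and two in the second, which is the exception.
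\end{proof}

\begin{lemma}
Let $\sigma=\sigma_{j'}$ with $j'$ in block $i'$, and let $Z$ be a $(D+2)$-family of size at most $11$. Its branch times can be clustered so that the following holds. Take any list of at most $300$ subfamilies $Y$, with repetition allowed, each of size at most $10$ and spread at most $2\sigma$. Take any $s\in[1/(20\sigma),1/\sigma]$. Then there are a set of at most $C$ signals of memory $H_1$ and a point $\zeta$, with $\Re\zeta=s$ and $|\zeta|\le2/(\eta\sigma_{iJ})$, such that
$$\prod_YW_Y(\zeta)\ge\exp\Big(-F\sum_Y\cost(Y)-C\eta F\Big).$$
\end{lemma}

\begin{proof}
Choose $j$ so that $j$ and $j+3$ lie in block $i$ and are exceptional for no subfamily of $Z$, and so that no two branch times are at a distance in $(\sigma_j,\sigma_{j+6}]$. Fewer than $J$ values are excluded. Cluster together the times within $\sigma_j$ of each other.

Put $s_1=1/\sigma_{j+1}$. Adding up \eqref{hyp} over all nodes $v$ of all $Y$ in the list, we find $\zeta_0$ with $\Re\zeta_0=s_1$, $|\Im\zeta_0|\le1/(\eta\sigma_j)$, and
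\begin{equation}\label{nodes}
\sum_Y\sum_v\log W_v(\zeta_0)\ge-F\sum_Y\sum_vc_{k_v}-1.
\end{equation}
Fix $Y$, and let $V=-\sum_v\log W_v(\zeta_0)+F\sum_{\{u,v\}}\min(k_u,k_v)+C\eta F$. Since every $W_v(\zeta_0)$ is moderate, we may assume $2\le V\le CF$.

\textit{Step 1: telling two nodes apart.} Let $u,v$ be nodes in one cluster, and put the time origin at the first branch time of $Y$ in that cluster. Pick members $x^u,x^v$ of the two nodes. They first differ at a time $b\in[-2\sigma,-\sigma_{j+6})$. By \eqref{hyp} for $j+3$, there are a signal $f$ and a point $\zeta'$, with $\Re\zeta'=1/\sigma_{j+4}$ and $|\zeta'|\le2/(\eta\sigma_{j+3})$, such that $|e^{\zeta'b}(\wh f_{x^v}-\wh f_{x^u})(\zeta')|\ge e^{-F}/2$. With $w=\sigma_{j+2}$, define the entire functions
$$\alpha_x(t)=\frac1w\sum_{t'}(\beta*f)_x(t')e^{-(t-t')^2/w^2},\qquad d(t)=\alpha_{x^v}(t)-\alpha_{x^u}(t).$$
They are bounded by $C$ on $|\Im t|\le w$. The two convolutions change the transform at $\zeta'$ by a factor between $1/C$ and $C$ in modulus, and times with $|t-b|>\sigma_{j+5}$ contribute negligibly to it. So $|d(t_0)|\ge e^{-(1+C\eta)F}$ for some integer $t_0$ within $\sigma_{j+5}$ of $b$.

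Let $t_1$ maximize $|d(t)|e^{-8F|t-t_0|/w}$ over the complex disc $|t-t_0|\le w$. Then $|t_1-t_0|\le w/4$, $|d(t_1)|\ge|d(t_0)|$, and $|d|\le e|d(t_1)|$ within distance $w/(8F)$ of $t_1$. By the Schwarz lemma, $|d(t_1+t)|\ge|d(t_1)|/2$ for $|t|\le T:=w/(64F)$. Put
$$\chi^{uv}_x(t)=\big(\alpha_x(t_1+t)-\alpha_{x^u}(t_1+t)\big)\frac{d(t_1)}{d(t_1+t)}.$$
For $|t|\le T$, up to negligible errors, this equals $0$ on all of node $u$ and $d(t_1)$ on all of node $v$, since it essentially reads only bits at negative times.

\textit{Step 2: one cluster.} Order the nodes of the cluster by decreasing size. For each node $v$, take $k_v$ functions $\partial^a\wh f(\zeta_0)$ whose determinant on $v$ is within a moderate factor of $W_v(\zeta_0)$. Replace each of them by
$$\sum_{0\le t\le N/s_1}(-t)^ae^{-\zeta_0t}f_x(t)\prod_{u<v}\chi^{uv}_x(t).$$
On the columns belonging to the cluster, these functions form a block triangular matrix, up to negligible errors. Each pair $u<v$ contributes a factor $d(t_1)^{k_v}$ to its determinant.

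Expand the products. After truncating the Gaussian, Lemma 2 shows that $\alpha_x(t_1+t)$ is a moderate multiple of a signal of memory $H_1$, up to a negligible error. The factors not involving $x$ are holomorphic and bounded by $C$ on $|t|\le T$, and $T\ge Q^{1/2}/s_1$. With negligible error, we may replace their product by its Taylor polynomial of degree $N$ and then sum over all $t\ge0$.

This leaves derivatives of transforms at $\zeta_0$, of orders $a+l$ with $l\le N$, whose coefficients are moderate multiples of $T^{-l}$. By Cauchy's formula, each term is an integral of values on $|\zeta-\zeta_0|=rs_1/2$. The mass is moderate, because $T^{-l}(a+l)!\,(2/rs_1)^{a+l}$ is. By multilinearity, each cluster therefore has a determinant of values of transforms on this circle, and the product of these determinants is at least $e^{-V}$ in modulus.

\textit{Step 3: all clusters.} Put the origin at the first branch time of $Y$, and let $t_I$ be its first branch time in cluster $I$. Let $k$ be the size of $Y$, and $k_I$ the total size of its nodes in $I$. Apply Lemma 3, after a moderate normalization, on the disc $|\zeta-\zeta_0|<s_1/2$. The coordinates are the pairs $(I,f)$, with $f$ any signal from Step 2. A column $(x',x'')$ belonging to $I$ has $(I,f)$-coordinate $e^{\zeta t_I}(\wh f_{x'}-\wh f_{x''})(\zeta)$, and its coordinates for other clusters are zero.

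We obtain a point $\zeta_1$ with $|\zeta_1-\zeta_0|\le\eta s_1$, and $k_I$ rows for each $I$, with determinant at least $e^{-V-C\eta F}$ in modulus. Every row of order at most $k^2$ is a combination of the chosen ones with coefficients at most $Q$.

Let $\mathsf D_I=\frac{s_1}2(\partial+t_I)$ and $d_{II'}=\frac{s_1}2(t_{I'}-t_I)$. Then $\mathsf D_{I'}=\mathsf D_I+d_{II'}$, and $|d_{II'}|\ge Q^4$ for $I\ne I'$. Put $\Delta_I=\prod_{I'\ne I}d_{II'}^k$. To a chosen row of order $a<k$ and coordinate $(I,f)$, attach the function
$$\Big(\mathsf D_I^a\prod_{I'\ne I}\mathsf D_{I'}^k\,\wh f\,\Big)(\zeta_1).$$
For every $I'$, divide the columns belonging to $I'$ by $e^{-\zeta_1t_{I'}}\Delta_{I'}$, and expand the operator in powers of $\mathsf D_{I'}$ on those columns. For $I'=I$ the leading term is the chosen row. All other terms, including those with $I'\ne I$, are rows of order less than $k^2$ with coefficients at most $CQ^{-4}$. So the new determinant is at least half the old one in modulus.

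Expanding once more in powers of $\partial$, we find a determinant $\Psi_Y(\zeta)$ on $Y$ of functions $\partial^a\wh f(\zeta)$, $a<k^2$, with
$$\big|e^{\zeta_1\sum_Ik_It_I}\Psi_Y(\zeta_1)\big|\ge e^{-V-C\eta F}.$$
The columns belonging to $I$ vanish before time $t_I$, so $e^{\zeta\sum k_It_I}\Psi_Y(\zeta)$ is moderate throughout $\Re\zeta\ge s$. On the line $\Re\zeta=s$ the exponential is bounded by $C$. Apply \eqref{poisson}, whose measure $\nu_{\zeta_0}$ is the same for every $Y$. Summing over the list and using \eqref{nodes} finishes the proof.
\end{proof}

\subsection{Exploiting a Repeat}

We now prove Proposition 8. Let $X=\{x^0,\dots,x^k\}$ be a $D$-family with $k\le10$ and first branch time $0$.

\textit{The auxiliary string.} Put $\ell=QH_1$. Among the substrings of length $3\ell$ ending at $-1,\dots,-(3D\ell+1)$, two are equal. If their distance is less than $\ell$, replace it by a multiple in $[\ell,2\ell)$. In either case we get $d\in[\ell,3D\ell]$ such that $x^0_t=x^0_{t-d}$ on an interval of $\ell$ negative times. Let $b$ be the first later time at which $x^a_t\ne x^a_{t-d}$ for some $a$. Then $-3D\ell\le b\le0$. Define
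$$U_t=x^0_t\quad(t<b),\qquad U_t=x^0_{t-d}\quad(b\le t<b+d),\qquad U_t=0\quad(t\ge b+d).$$
New substrings arise only at the two junctions, so $X\cup\{U\}$ is a $(D+2)$-family. The string $(x^a_{t-d})_t$ agrees with $U$ on $[b-\ell,b+\ell)$. Hence, by \eqref{local}, if $f$ has memory $H_1$ and $|t-b|\le\ell/2$, then up to a negligible error
\begin{equation}\label{filter}
f^\circ_{x^a}(t):=(\beta*f)_{x^a}(t)-(\beta*f)_{x^a}(t-d)=(\beta*f)_{x^a}(t)-(\beta*f)_U(t).
\end{equation}
The right side vanishes for $t<b$.

Relabel so that $x^0$ agrees with $U$ the longest, and let $b^*\le\infty$ be the time of their first difference. Discard the at most two $j'$ in block $i'$ for which $|b|$ or $|b^*|$ lies in $(\sigma_{j'},\sigma_{j'+1}]$. Fix any other $j'$ such that the spread of $X$ is at most $\sigma=\sigma_{j'}$. Since $b<0$ forces $b^*=b$, there are three cases:
$$\text{(I) }\ |b|,|b^*|\le\sigma;\qquad\text{(II) }\ b=0,\ b^*>Q\sigma;\qquad\text{(III) }\ b<-Q\sigma.$$
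Let $h=20$ in case (I) with $k=10$, and $h=2$ otherwise. Put $\Lambda=N\sigma$.

We will apply Lemma 10 with $s=1/(h\sigma)$ and a list chosen below, taking $Z=X$ in case (II) and $Z=X\cup\{U\}$ otherwise. By Cauchy's formula, we can replace the derivatives in each $W_Y(\zeta)$ by values at points $u$ with $|u-\zeta|=1/\Lambda$, losing a moderate factor. As $|\wh\beta(u)|\ge1/2$, we can also replace $f$ by $\beta*f$. This gives at most $C$ pairs $(f,u)$. In cases (I) and (II), let $P_a$ be the vector with coordinates
\begin{equation}\label{coord}
\sum_{t\ge0}\big((\beta*f)_{x^a}-(\beta*f)_U\big)(b+t)\,e^{-ut}.
\end{equation}

\textit{Products of coordinates are transforms.} Take a product of $h/2$ coordinates and $h/2$ conjugated coordinates. It corresponds to pairs $(f_l,u_l)$, $1\le l\le h$, with $\zeta^*=\sum_lu_l$ within $h/\Lambda$ of $1/\sigma$. Define
$$G_x(t)=\sum\ \prod_{l=1}^h(f_l^\circ)_x(b+t_l)\,e^{-u_l(t_l-t)},$$
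summing over integer tuples with $\lfloor\frac1h\sum t_l\rfloor=t$ and all $|t_l-t|\le\Lambda$. The coefficients are bounded by $C$. By Lemma 2, $G_x(t-\tau)$ with $\tau=\Lambda+b$ is, up to a negligible error, a moderate multiple of a signal of memory $Q^2H_1$.

For $t<-\Lambda$, the value $G_{x^a}(t)$ does not depend on $a$. For $-\Lambda\le t<0$ it is negligible by \eqref{filter}, since some $t_l$ is negative. In $\sum_{t\ge0}G_{x^a}(t)e^{-\zeta^*t}$, the terms with $t\ge\Lambda/(2h)$ are negligible, as are those with a negative $t_l$. For the remaining terms the condition $|t_l-t|\le\Lambda$ holds automatically. So this sum equals the chosen product of coordinates of $P_a$, up to a negligible error.

By Lemma 6, in cases (I) and (II) it suffices to show that
\begin{equation}\label{goal}
\mathcal A\ge e^{-\lambda c_kF-C\eta F},
\end{equation}
where $\mathcal A$ is the largest modulus of the determinant on $X$ of $k$ such products.

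\textit{Linear algebra.} Write $|\cdot|$ for the sup norm and $\vol$ for the largest modulus of a maximal minor. Let $n_a=P_a\otimes\overline{P_a}$ and $w_{ab}=\vol(P_a,P_b)$. We use three inequalities, in which $\gtrsim$ hides absolute constants and the last assumes $h=2$:
\begin{gather}
\vol\big((n_a)_{a\in E}\big)\gtrsim\vol\big((P_a)_{a\in E}\big)\prod_{a\in E}|P_a|,\label{la1}\\
\vol(n_0,n_1,n_2)\gtrsim w_{01}w_{02}w_{12},\label{la2}\\
\mathcal A\cdot\min_a|P_a|^2\gtrsim\vol(n_0,\dots,n_k).\label{la3}
\end{gather}
For \eqref{la1}, apply to the second tensor factor a functional of norm $1$ that is $\gtrsim|P_a|$ in modulus on each $\overline{P_a}$. For \eqref{la2}, let $e_a$ be a coordinate attaining $|P_a|$, and let $m_{ab}(P)$ be a minor of $(P_a,P)$ attaining $w_{ab}$ at $P=P_b$. The forms $|e_0|^2$, $m_{01}\overline{e_1}/|P_0|$, and $m_{02}\overline{m_{12}}/(|P_0||P_1|)$ have bounded coefficients and give a triangular matrix. For \eqref{la3}, subtract the smallest $n_a$ from the others.

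\textit{Case (I).} Here $Z$ has spread at most $2\sigma$. If $k\le9$, then \eqref{la1} and \eqref{la3} give
$$\mathcal A\gtrsim\vol(P_0,\dots,P_k)\prod_{a=2}^k|P_a|.$$
Use the list consisting of $Z$ and the $k-1$ pairs $\{U,x^a\}$ with $a\ge2$. Unless $Z$ is the exception of Lemma 9, the total cost is at most $c_{k+1}+k-1$. The table of the $c_k$ shows that this is at most $\lambda c_k$.

In the exception $k=2$. By \eqref{la1}--\eqref{la3}, we have both $\mathcal A\gtrsim\vol(P_0,P_1,P_2)\min|P_a|$ and $\mathcal A\min|P_a|^2\gtrsim w_{01}w_{02}w_{12}$. Therefore
$$\mathcal A^3\gtrsim\vol(P_0,P_1,P_2)^2\,w_{01}w_{02}w_{12}.$$
Use the list consisting of $Z$ twice and the three triples containing $U$. Its cost is $2\cdot4+3\cdot2=14=3\lambda c_2$. This is the source of the constant $14/3$.

If $k=10$, consider the eleven forms $e_b^{10-b}\,\overline{e_b}^{\,10}\prod_{a<b}m_{ab}$, $0\le b\le10$. They give a triangular matrix on $P_0,\dots,P_{10}$. So, up to a moderate factor, $\mathcal A\ge\prod_{a<b}w_{ab}\prod_a|P_a|^{20}$. The corresponding list has $55$ triples and $220$ pairs, and its cost is at most $55\lambda+220\le\lambda c_{10}$. This proves \eqref{goal} in case (I).

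\textit{Case (II).} Now $P_0$ is negligible. By \eqref{la1}, up to a negligible error,
$$\mathcal A\gtrsim\vol(P_1-P_0,\dots,P_k-P_0)\prod_{a=1}^k|P_a-P_0|.$$
Use the list consisting of $X$ and the $k$ pairs $\{x^0,x^a\}$. Its cost is $\cost(X)+k\le\lambda c_k$, by Lemma 9 and the table.

\textit{Case (III).} Use the list consisting of $X$ and $k$ copies of $\{U,x^0\}$, whose cost is again $\cost(X)+k\le\lambda c_k$. Let $(f_1,u_1)$ be the conjugate of the pair obtained for $\{U,x^0\}$, and let $\kappa$ be the value of \eqref{coord} for $(f_1,u_1)$ and $a=0$. For each of the $k$ pairs $(f_2,u_2)$ obtained for $X$, define $G$ as above, but with second factor $(\beta*f_2)_x(t_2)$ and with $\tau=\Lambda$.

The first factor is the same for all members of $X$ when $t_1\le2\Lambda$, and it is negligible for $-2\Lambda\le t_1<0$. Differences of the second factor across $X$ vanish for $t_2<0$. So the earlier computation applies to $G_{x^a}-G_{x^0}$. This difference is negligible for $t<0$, and its transform at $u_1+u_2$ is $\kappa\,\wh\beta(u_2)\big((\wh f_2)_{x^a}-(\wh f_2)_{x^0}\big)(u_2)$, up to a negligible error. The determinant on $X$ is thus at least $W_{\{U,x^0\}}(\zeta)^kW_X(\zeta)$ in modulus, up to a moderate factor. Lemma 6 completes the proof of Proposition 8.\qed

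\subsection{Finishing the Proof of \eqref{main}}

Let $i_l=2+2^{l+1}$ and $F_l=(\lambda+C\eta)^lF_0$, so that $i_0=4$ and $i_{l+1}=2i_l-2$. Let $l^*\ge0$ be least with $\sigma_{i_{l^*}J}\ge n$. Then $2^{l^*}\le1+L/\log Q$. Since $\log Q\le C_\eta L$,
$$F_{l^*}\le C_\eta(\log Q)^{2+\ep}\Big(1+\frac L{\log Q}\Big)^{\gamma+\ep}\le C_\eta L^{\gamma+\ep}(\log Q)^{2-\gamma}.$$
In particular $F_{l^*}\le L^3$. The lower bound on $F$ required in Proposition 8 holds at every step, because $\lambda>2$. Starting from Proposition 7 with $D=\lceil\delta\rceil+1+2l^*$, we obtain $\mathcal H(i_{l^*},F_{l^*},\lceil\delta\rceil+1)$.

The word preceding the first difference of $x$ and $y$ consists of zeros followed by a prefix of $x$. So $\{x,y\}$ is a $(\delta+1)$-family, of spread $0$. Hence, for some $j$ in block $i_{l^*}$, there are a signal $f$ and a point $\zeta$ with $\Re\zeta=1/\sigma_{j+1}\le1/n$ and $|\Im\zeta|\le1/(\eta\sigma_j)$ such that $|\wh f_x(\zeta)-\wh f_y(\zeta)|\ge e^{-F_{l^*}-2}$. The point $e^{-\zeta}$ is admissible, so Lemma 1 gives
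$$-\log\TV(\mu_x,\mu_y)\le C_\eta K^2F_{l^*}.$$
As $\log Q\le C_\eta(\log2\delta)(\log L)$, inequality \eqref{main} follows.

\section{Remaining Proofs of Lemmas}

\begin{proof}[Proof of Lemma 1]
For functions $\chi_1,\dots,\chi_k:\{0,1\}\to\{0,1\}$, and with $i_0=0$, put
$$\Pi(Z)=\sum_{0<i_1<\dots<i_k}\Big(\prod_l\chi_l(x_{i_l})-\prod_l\chi_l(y_{i_l})\Big)\prod_lZ_l^{\,i_l-i_{l-1}-1}.$$
Then $|\Pi(Z)|\le\prod_l(1-|Z_l|)^{-1}$. Form the same sum for traces of $x$ and $y$, padded with zeros, in variables $w_l$. Its expectation is $p^k\Pi(q+pw_1,\dots,q+pw_k)$. Hence, if all $|Z_l-q|<p$,
$$|\Pi(Z)|\le2\,\TV(\mu_x,\mu_y)\prod_l(p-|Z_l-q|)^{-1}.$$
In terms of $\xi=1/(1-Z)$,
$$1-|Z|^2=\frac{2\Re\xi-1}{|\xi|^2},\qquad p^2-|Z-q|^2=\frac{2p\Re\xi-1}{|\xi|^2}.$$
Suppose all $\Re\xi_l\ge\frac12+2a$, where $0<a\le\frac12$, and let $Z_l(\tau)$ correspond to $\xi_l+\tau$. Since $|\xi_l+\tau|\le|\xi_l|(1+2|\tau|)$, the function
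$$\Pi(Z(\tau))\,(\tau+1)^{-2k}\prod_l(1-|Z_l|)$$
is bounded by $C^k$ on the strip $-a\le\Re\tau\le1/p$, and by $C^k\TV(\mu_x,\mu_y)$ on its right edge. The three lines theorem gives
\begin{equation}\label{three}
|\Pi(Z)|\prod_l(1-|Z_l|)\le C^k\,\TV(\mu_x,\mu_y)^{a/(a+1/p)}.
\end{equation}

It suffices to treat a monomial $f$, of degree $m<\sqrt M$. Its transform is a sum over placements of a rooted tree with $m$ edges in the positive integers, each child lying weakly to the left of its parent. Group the placements by the weak order of the vertices. There are at most $(m+1)^{m+1}$ groups. Each contributes a sum $\Pi(Z)\prod_lZ_l$ with $k\le m+1$, multiplied by $M^{-m}\prod_e(1-|z_e|)$. Here $Z_l$ is $e^{-\zeta}$ times the product of the $z_e$ over the edges crossing the $l$th gap.

For $l\ge2$, choose a vertex at $i_{l-1}$ closest to the root. The edge to its parent crosses gap $l$, and these edges are distinct. Therefore $\prod_l(1-|Z_l|)\ge(1-|e^{-\zeta}|)\prod_e(1-|z_e|)$.

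By Cauchy--Schwarz, $Z_l=e^{-S+i\Theta}$ with $|\Theta|\le KS+\sqrt S$. It follows that
$$\Re\xi_l-\frac12=\frac{1-|Z_l|^2}{2|1-Z_l|^2}\ge\frac1{CK^2}.$$
Apply \eqref{three} to each group. The factor $M^{-m}$ reduces the total constant $(C(m+1))^{m+1}$ to at most $M/2$.
\end{proof}

\begin{proof}[Proof of Lemma 2]
Let $B_d(\theta)=\sum_a\beta(a-d)e^{a/H-i\theta a}$. For $a\ge0$,
$$\beta(a-d)=\frac1{2\pi}\int_{-\pi}^\pi B_d(\theta)\,e^{(-1/H+i\theta)a}\,d\theta.$$
We always have $|B_d|\le e^2$. For $16/\rho\le|\theta|\le\pi$, summing the geometric series gives
$$|B_d(\theta)|\le e\Big(\frac{(e+1)\pi}{2\rho|\theta|}\Big)^N\le e^{1-N}.$$
Discarding these $\theta$ changes the kernel by at most $6He^{-N}$ in $\ell^1$. What remains is an integral of admissible operations $R_z$, of mass at most $15MH$. This treats a single quantity $(\beta*f)_x(t-d)$, and the lemma follows on multiplying out.
\end{proof}

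\begin{proof}[Proof of Lemma 3]
We use the following consequence of the minimum modulus theorem [12, Chapter I, Theorem 11]. If $g$ is holomorphic with $|g|\le B$ on $|z|\le99$, and $|g(z_0)|\ge b$ for some $|z_0|\le2$, then $|g|\ge b(b/B)^C$ on some circle $|z|=t$ with $1\le t\le2$.

Suppose first that, after rescaling, $\Vol(|z|\le100)\le e^G\Vol(|z|\le1)$ with $G\ge1$. Change the basis $e_1,\dots,e_k$ so that rows attaining $\Vol(|z|\le1)$ are the unit vectors. By Cramer's rule and Cauchy's estimates, all rows of order at most $k$ on $|z|\le99$ have norm at most $Ce^G$. We claim that for each $j\le k$ there are $j$ rows of orders less than $j$, at one point of $|z|\le2$, with a $j\times j$ minor of modulus at least $e^{-CG}$.

This is clear for $j=1$. Given it for some $j<k$, let $B(z)$ be the matrix of these rows as a function of $z$. The minor is at least $e^{-CG}$ in modulus on some circle $|z|=t\in[1,2]$. Suppose that, on this circle, adjoining to $B$ any row of order $0$ or any row of $B'$ gives maximal minors of modulus at most $\kappa$.

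Let $\Pi(z)$ be the orthogonal projection onto $\ker B(z)$. Every such extra row has norm at most $\kappa e^{CG}$ on $\ker B(z)$. Differentiating $B\Pi=0$ along the circle shows that the derivative of $\Pi$ also has norm at most $\kappa e^{CG}$. So a unit vector $v$ in the kernel at one point satisfies $|\sum_av_ae_a|\le\kappa e^{CG}$ on the whole circle, and hence inside it. But the unit vectors occur as rows inside, so $\kappa\ge e^{-CG}$. This proves the claim.

Now suppose $\Vol(D(z_0,r\varrho))\ge e^{-g}\Vol(D(z_0,\varrho))$. If $r$ is small enough, pigeonholing gives $\varrho'\in[r\varrho,\eta\varrho/100]$ such that the claim applies on $D(z_0,\varrho')$ with $CG\le\eta g/2+C$. We obtain $z_1\in D(z_0,2\varrho')$ and $k$ rows at $z_1$. After multiplying rows of order $a$ by $(\varrho')^a$, their determinant $\Delta$ satisfies
$$|\Delta|\ge e^{-\eta g/2-C}\Vol(D(z_0,100\varrho')).$$
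By Cauchy's formula, $\Vol(D(z_1,r\varrho'))\ge|\Delta|/C_\eta$. So we can repeat the argument with $(z_1,\varrho')$ in place of $(z_0,\varrho)$, and $\eta g/2+C_\eta$ in place of $g$.

Start with $g=V$ and perform $\lceil\log V\rceil+1$ rounds. The total loss in the logarithm of the determinant is at most $\eta V+C_\eta\log V$. In the last round $g\le C_\eta$ and $\varrho'\ge V^{-C_\eta}$, so $\Vol(D(z_1,\varrho'))\le C_\eta|\Delta|$. Cramer's rule and Cauchy's estimates now give the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma 5]
(a) Put $G=\beta*(f_x-f_y)$ and $\Gamma(\zeta)=\sum_{t\ge0}G(t)e^{-t^2/w^2-\zeta t}$. If $\xi$ is a centered Gaussian of variance $2/w^2$, then $\wh G(\zeta)=\mathbb E\,\Gamma(\zeta+\xi)$. With $s_0=\Re\zeta$, the event $|\xi|>s_0/2$ contributes at most
$$2\sum_{t\ge0}e^{-s_0t}\,\mathbb P\big(|\xi-2t/w^2|>s_0/2\big)\le Cs^{-1}e^{-s_0^2w^2/64},$$
as one sees by splitting the sum at $t=s_0w^2/8$. Since $s_0^2w^2\ge F/\eta$, some $|\xi|\le s_0/2$ has $|\Gamma(\zeta+\xi)|\ge e^{-V}/4$. Apply the Poisson inequality to $\Gamma/(6w)$, whose boundary values are $(A_x-A_y)/2$.

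(b) Expand a product of $k\le10$ modes as a sum over $(t_1,\dots,t_k)$. Put $t=\max t_l$ and $a_l=t-t_l$, and let a bar denote the mean. Then
$$\prod_le^{-t_l^2/w^2}=e^{-\sum_l(a_l-\bar a)^2/w^2}\int\frac{w\,e^{w^2(s'+i\xi)^2/(4k)}}{2\sqrt{\pi k}}\,e^{-(s'+i\xi)(t-\bar a)}\,d\xi.$$
This expresses $\Pi_x-\Pi_y$ as an integral of differences of transforms, at $s'+ih+i\xi$, of the functions
$$(3w)^{-k}\sum_{\min a_l=0}e^{-\sum_l(a_l-\bar a)^2/w^2+(s'+i\xi)\bar a}\prod_le^{i\omega_la_l}(\beta*f_l)_x(t-a_l).$$
The differences vanish for $t<0$. The density in $\xi$ has modulus at most $e^{\eta F}$ times a Gaussian density of variance $2k/w^2$. With $a^*=\max a_l$, the exponential in the last display has modulus at most $e^{\eta F-(a^*)^2/(4w^2)}$. Restricting to $|\xi|\le s'/\eta$ and $a^*\le H$ therefore costs at most $e^{-F/(C\eta)}$.

Finally, apply Lemma 2 to the truncated sums. Its proof adds only operations of memory $H\le L^3/s'$, so the resulting signals have memory $L^3/s'$. It introduces a factor at most $e^{C\eta F}$ and a further error $e^{-F/(C\eta)}$. For small $\eta$ the total error is below $e^{-200F}$.
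\end{proof}

\end{document}
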